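\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\cl}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\cc}[1]{\ensuremath{\mathsf{#1}^{cc}}}
\newcommand{\dt}[1]{\ensuremath{\mathsf{#1}^{dt}}}
\newcommand{\pb}[1]{\textup{\textsc{#1}}}
\newcommand{\Ind}{\pb{Ind}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\own}{\operatorname{own}}

\begin{document}

\begin{center}
{\LARGE Separations in Communication Complexity and \cl{TFNP}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract.}
In the communication version of \cl{TFNP}, a reduction may compute each part of its output by an arbitrary short two-party protocol. Strong lower bounds are known in this model for reductions to \cl{PLS} and \cl{PPA}, but to our knowledge none was known for the pigeonhole class \cl{PPP}. We show that $\cl{PLS}\not\subseteq\cl{PPP}$ and $\cl{PPA}\not\subseteq\cl{PPP}$ in communication complexity, with a gap of $O(\log n)$ versus $n^{\Omega(1)}$. We also show that $\cl{EOPL}\not\subseteq\cl{UEOPL}$ and $\cl{PPP}\not\subseteq\cl{PPADS}$. With earlier work, this determines every inclusion among the communication versions of the nine classes studied by G\"o\"os, Hollender, Jain, Maystre, Pires, Robere and Tao, who asked for such analogues of their black-box separations.

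The main tool extends Yannakakis's clique-versus-independent-set protocol to rectangles that may overlap. There are two further consequences. Some function with polynomial-size monotone circuits needs size $2^{n^{\Omega(1)}}$ as a monotone projection of the clique--colouring problem. Also, unary Nullstellensatz does not simulate Nullstellensatz over the integers, which answers a second question of the same authors.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Separations in Communication \cl{TFNP}}

Our main result is a lower bound for reductions to the pigeonhole principle that are carried out by two communicating players. It supplies the missing separations in Figure~\ref{fig}, and it has consequences in monotone complexity and proof complexity.

\subsection{\cl{PLS} and \cl{PPA} vs.\ \cl{PPP}}

The classical subclasses of \cl{TFNP} are defined by reductions to complete problems. In the black-box model the reduction is computed by shallow decision trees. In the communication model~\cite{GKRS,RGR}, Alice holds $x$, Bob holds $y$, and every decision tree is replaced by a short protocol. For \cl{PPP} this reads as follows.

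\begin{description}
\item[\cl{PPP}-protocols.] There are $M+1$ pigeons and $M$ holes. Each pigeon has a protocol that selects its hole on input $(x,y)$. Each pair of pigeons has a protocol that outputs a solution whenever the two select the same hole. The cost is $\log(M+1)$ plus the length of the longest protocol.
\end{description}

Protocols can simulate decision trees, so communication lower bounds imply black-box ones. They are also lower bounds in monotone complexity: \cc{FP} captures monotone formulas~\cite{KW}, \cc{PLS} captures monotone circuits~\cite{Raz}, and \cc{PPA} captures monotone span programs over $\mathbb F_2$~\cite{GKRS}. Lifting theorems give strong lower bounds for these three classes~\cite{RM,GGKS,PR}. For \cc{PPP} we know of no earlier superpolylogarithmic bound for an explicit problem.

Beame et al.~\cite{BCEIP} proved $\cl{PPA}\not\subseteq\cl{PPP}$ in the black-box model. G\"o\"os et al.~\cite{GHJ} proved $\cl{PLS}\not\subseteq\cl{PPP}$, completed the black-box picture, and asked whether their results have communication analogues~\cite[\S2.5, question~6]{GHJ}. We show that both separations do.

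\begin{theorem}\label{thm:ppp}
There are explicit communication search problems $S_1,S_2$ on $n$-bit inputs with $\cc{PLS}(S_1)=O(\log n)$ and $\cc{PPA}(S_2)=O(\log n)$, such that every \cl{PPP}-protocol for either has cost $n^{\Omega(1)}$.
\end{theorem}

\begin{figure}[t]
\centering
\begin{tikzpicture}[xscale=1.15,yscale=0.9,every node/.style={inner sep=3pt}]
\node (fp) at (0,0) {\cc{FP}};
\node (ue) at (2,0) {\cc{UEOPL}};
\node (eo) at (4.2,0) {\cc{EOPL}};
\node (so) at (6,1.4) {\cc{SOPL}};
\node (ad) at (6,-1.4) {\cc{PPAD}};
\node (as) at (7.8,0) {\cc{PPADS}};
\node (ls) at (10.2,1.4) {\cc{PLS}};
\node (pp) at (10.2,0) {\cc{PPP}};
\node (pa) at (10.2,-1.4) {\cc{PPA}};
\foreach \a/\b in {fp/ue,ue/eo,eo/so,eo/ad,so/as,ad/as,so/ls,ad/pa,as/pp}
  \draw[->,gray] (\a)--(\b);
\draw[->,dashed,thick] (ls)--node[right]{\footnotesize Thm.~\ref{thm:ppp}}(pp);
\draw[->,dashed,thick] (pa)--node[right]{\footnotesize Thm.~\ref{thm:ppp}}(pp);
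\draw[->,dashed,thick] (eo) to[bend right=35] node[above]{\footnotesize Thm.~\ref{thm:ueopl}}(ue);
\draw[->,dashed,thick] (pp) to[bend right=25] node[above]{\footnotesize Thm.~\ref{thm:ppads}}(as);
\end{tikzpicture}
\caption{Communication classes. Solid arrows are inclusions. Dashed arrows are the non-inclusions proved here. No inclusion holds beyond those implied by the solid arrows.}
\label{fig}
\end{figure}

\subsection{Two further separations}

The same tools give two more separations, again with a gap of $O(\log n)$ versus $n^{\Omega(1)}$.

\begin{theorem}\label{thm:ueopl}
$\cc{EOPL}\not\subseteq\cc{UEOPL}$.
\end{theorem}
\begin{theorem}\label{thm:ppads}
$\cc{PPP}\not\subseteq\cc{PPADS}$.
\end{theorem}

Three other separations follow from published results.
\begin{itemize}
\item $\cc{UEOPL}\not\subseteq\cc{FP}$, by lifting~\cite{RM} the query lower bound of~\cite{HY}.
\item $\cc{PPAD}\not\subseteq\cc{PLS}$, by lifting~\cite{GGKS} the black-box separation of~\cite{Mor}.
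\item $\cc{SOPL}\not\subseteq\cc{PPA}$, by lifting~\cite{PR} the Nullstellensatz bound of~\cite[Theorem~2]{GHJ}.
\end{itemize}
Any inclusion not implied by Figure~\ref{fig} would contradict one of these seven separations by transitivity. Hence we have the following.

\begin{corollary}
The communication versions of the nine classes in Figure~\ref{fig} satisfy exactly the same inclusions as their black-box versions.
\end{corollary}

\subsection{Consequences}

A \emph{clique--colouring program} for a monotone function $f$ consists of an integer $k$ and a graph whose edges are labelled by variables or by the constant $1$. The subgraph of edges true under an input $a$ must contain a $k$-clique if $f(a)=1$, and must be $(k-1)$-colourable if $f(a)=0$. The size is the number of vertices. For example, a monotone projection from $f$ to Tardos's function~\cite{Tar} gives such a program. The clique--colouring problem is famously hard for monotone circuits. We show that it cannot simulate them either.

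\begin{corollary}\label{cor:clique}
Some $n$-variate function has polynomial-size monotone circuits but requires clique--colouring programs of size $2^{n^{\Omega(1)}}$.
\end{corollary}

Our problem for \cl{PPA} has a short Nullstellensatz refutation over $\mathbb Z$. This gives a negative answer to~\cite[\S2.5, question~3]{GHJ}.

\begin{corollary}\label{cor:zns}
There are $O(\log n)$-width CNF formulas with $\mathbb Z$-Nullstellensatz refutations of degree $O(\log n)$ and polynomial size, for which every unary Nullstellensatz or unary Sherali--Adams refutation of degree $n^{o(1)}$ has size $\exp(n^{\Omega(1)})$. Moreover, $\bigcap_{p\text{ prime}}\cl{PPA}_p^{dt}\not\subseteq\dt{PPP}$.
\end{corollary}

\subsection{Techniques}

Fix a hole of a \cl{PPP}-protocol and consider the rectangles on which some pigeon selects it. The search problem is easy on the intersection of any two of them. If they were disjoint, Yannakakis's protocol~\cite{Yan} would find the one containing the input. The hole could then point back to its pigeon, and we would have a reduction to \cl{PPADS}, which Sherali--Adams pseudo-distributions can rule out.

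For decision trees, disjointness is arranged by \emph{glueing}, a technique from~\cite{BCEIP} made explicit in~\cite{GHJ}. One extends each leaf by a few queries, so that two leaves that are individually far from a solution are also jointly far from one. This fails for rectangles. In $\mathbb Z_m^n$, neither $\{x:\sum_i x_i=0\}$ nor $\{x:\sum_{i>1}x_i=0\}$ says anything about a single coordinate, yet together they fix $x_1$.

Our \emph{disambiguation theorem} (Section~\ref{sec:dis}) uncovers such structure while the protocol runs. We show that two candidate rectangles either have almost no common columns, or have their common rows concentrated on few patterns. In the first case Bob makes progress as in Yannakakis's protocol. In the second, Alice names one candidate, and this exposes new fixed coordinates in many others. The number of candidates may grow, so we measure progress by a Hellinger-type potential that discounts each exposed coordinate.

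The potential drops by a constant factor per round even when Bob is adversarial. This lets us bound the failure probability under a pseudo-distribution with the exponential precision that the pigeonhole principle requires. The resulting inequality is a communication counterpart of the collision-free pseudo-expectations of Fleming et al.~\cite{FGPR}.

Section~\ref{sec:rect} adapts standard lifting tools~\cite{RM,GLMWZ,GPW,KMR} to our gadget. The lifting theorem for \cl{PPADS} proved there is a fairly direct consequence of them; see~\cite{FGGR} for a related argument. For \cl{PLS} we use the coefficient lower bound of~\cite{GHJ} as a black box.

\subsection{Open problems}

\begin{enumerate}
\item We do not prove a general lifting theorem for \cl{PPP}: our bound applies only to glueable problems. Does \dt{PPP} lift for every problem? Does \dt{PPAD}?
\item Can disambiguation handle collisions among three or more pigeons?
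\item The exponents in our lower bounds are small. Can they be made close to $1$?
\end{enumerate}

\section{Definitions}

\subsection{Search problems and formulations}

Throughout, $n$ is sufficiently large, $\Sigma=\{0,1\}^b$, and $q=|\Sigma|\le n$. A \emph{query problem} $S$ over $\Sigma^n$ is a set of partial assignments of size at most $\omega$, called \emph{certificates}, such that every $z\in\Sigma^n$ contains one. The task is to output a certificate contained in $z$. The negated certificates form an unsatisfiable CNF formula. A variable with a smaller domain is read through a fixed surjection from $\Sigma$.

Let $m=n^{300}$. In the communication problem $S\circ\Ind$, Alice holds pointers $x\in[m]^n$ and Bob holds $y\in\Sigma^{[n]\times[m]}$. They must solve $S$ on $y_x=(y_{1,x_1},\dots,y_{n,x_n})$. A rectangle is \emph{$\ell$-easy} if an $\ell$-bit protocol solves $S\circ\Ind$ on it.

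Let $T$ be the complete problem of a class \cl{C}, as in~\cite[\S3.2]{GHJ}. A \emph{formulation} of a communication problem consists of one protocol for each input symbol of an instance of $T$, and one protocol for each possible solution $o$ of $T$. The latter must output a solution of the communication problem whenever $o$ solves the computed instance. The cost is the logarithm of the number of input symbols plus the length of the longest protocol. We write $\cc{C}(\cdot)$ for the least cost, and \cc{C} for the class of problems of polylogarithmic cost. The measure $\dt{C}(\cdot)$ is defined in the same way with decision trees. Simulating each query gives $\cc{C}(S\circ\Ind)=O(\dt{C}(S)\log n)$.

Besides \cl{PPP}, we prove lower bounds against two classes.
\begin{description}
\item[\cl{PPADS}.] Nodes have successor and predecessor pointers, and an edge is present when the two agree. Node $1$ has no predecessor. The solutions are the nodes with an incoming but no outgoing edge, and node $1$ if it has no outgoing edge.
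\item[\cl{UEOPL}.] The nodes form a grid, with edges between consecutive rows given by pointers in the same way. A node is \emph{active} if it has an outgoing edge, or, in the last row, a non-null successor. The solutions include node $(1,1)$ if it is inactive, an active node in the last row, an inactive successor of an active node, and two active nodes in one row.
\end{description}

\subsection{Search problem zoo}

Let $N$ be a power of two. Each of the following problems has $n=N^{\Theta(1)}$ variables and $\omega\le3$.

\begin{description}
\item[\pb{Pigeon}.] Each of $N+1$ pigeons has a hole in $[N]$. A certificate is a collision.

\item[\pb{SoD}.] Each node of an $N\times N$ grid has an activity bit and, outside the last row, a successor in the next row. The distinguished node is $u^*=(1,1)$. A certificate shows that $u^*$ is inactive, that a node in the last row is active, or that an active node has an inactive successor. This is the \cl{PLS}-complete problem in the encoding of~\cite[\S8.2]{GHJ}.

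\item[\pb{Line}.] As in \pb{SoD}, but nodes outside the first row also have predecessors, and $u^*=(N/2,1)$. A certificate shows one of the following: $u^*$ is inactive; a node in the first or last row is active; an active node has a successor that is inactive, equals $u^*$, or does not point back; an active node other than $u^*$ has a predecessor that is inactive or does not point back. Joining $u^*$ to the top row by a fixed path in a new column puts this problem in \cl{EOPL}.

\item[\pb{Halving}.] There are levels $0,\dots,N$, each with $N$ tokens. Tokens on levels $1,\dots,N-1$ have activity bits. A fixed set of $N/2+1$ tokens is active on level $0$, and a fixed set of $N/2$ on level $N$. For $0\le i<N$, the \emph{left side} of interface $i$ consists of the tokens of level $i$ and $N/2$ dummies that are always active. The \emph{right side} consists of two copies of each token of level $i+1$; a copy is active if its token is. Every element of the interface points to an element on the other side. A certificate shows an active element whose target is inactive or does not point back.
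\end{description}

\pb{Halving} lies in \cl{PPA}. At interface $0$, take the $N+1$ active left elements and all $2N$ right elements. Match active elements that point to each other, and match the two copies of each inactive token. The number of elements is odd, and an unmatched one gives a certificate. This reduction, like those for the other three problems, reads $O(1)$ symbols per protocol. So each composed problem has cost $O(\log n)$ in its class.

\subsection{Glueability}

We use a local form of the glueability of~\cite[\S8.1]{GHJ}.

\begin{definition}
$S$ is \emph{$D$-glueable} if there is a family of partial assignments, called \emph{closed} and containing the empty assignment, with the following properties.
\begin{enumerate}
\item[(G1)] The union of two consistent closed assignments is closed.
\item[(G2)] If $\rho$ is closed and $|\rho|\le D$, then $S{\restriction}\rho$ has no decision tree of depth $D$.
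\item[(G3)] Each variable has a decision tree of depth at most $4$ that always queries it. Each leaf $\rho$ of this tree is closed or \emph{dead}, where dead means that $S{\restriction}\rho$ has a decision tree of depth $10D$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:glue}
\pb{SoD}, \pb{Line} and \pb{Halving} are $D$-glueable for $4\le D\le N/100$.
\end{lemma}
\begin{proof}
Call an assignment closed if the following hold.
\begin{enumerate}
\item[(i)] It contains no certificate.
\item[(ii)] If it assigns a pointer of $u$, then it determines the activity of $u$. If $u$ is active, it also determines that the target is active and, in \pb{Line} and \pb{Halving}, that the target points back. The predecessor of $u^*$ is exempt from the latter requirement.
\item[(iii)] In \pb{SoD} and \pb{Line} it makes no node in the last $2D$ rows active. In \pb{Line} the same holds for the first $2D$ rows.
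\end{enumerate}
Conditions (ii) and (iii) are preserved by unions. A certificate is either one activity bit, or concerns a pointer of an active element. In the latter case, the closed assignment containing that pointer already shows that the pointer is valid. This proves (G1).

For (G3), the tree of an activity bit queries only that bit, and the tree of a pointer queries the variables named in (ii). A leaf that is not closed contains a certificate or violates (iii). In the second case, following pointers towards the boundary finds a certificate within $10D$ queries.

For (G2), an adversary extends $\rho$ while maintaining (i) and (ii). It makes $u^*$ active, and otherwise answers new activity queries by $0$. When a pointer of an active element is queried, it chooses a target other than $u^*$ that has no assigned variable and is not fixed to be inactive. It makes the target active and, where required, point back. Such a target exists for $D+3$ queries, since at most $8D$ variables are assigned. Each query brings the active nodes at most one row closer to the boundary, so no certificate appears. But a depth-$D$ tree followed by three queries to check its output would find one.
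\end{proof}

\section{Rectangles and Pseudo-distributions}\label{sec:rect}

Let $\mu$ be the uniform measure on either player's inputs, and let $\mu_z$ be the uniform distribution on $\{(x,y):y_x=z\}$. Write $1_\rho(z)$ for the indicator of $\rho\subseteq z$.

A rectangle $X\times Y$ is \emph{aligned} with $\rho$ if, for each $i\in\dom\rho$, all $x\in X$ have the same pointer $x_i=a$ and all $y\in Y$ have $y_{i,a}=\rho_i$. A distribution of $x$ is \emph{$\kappa$-spread outside $I$} if $\Pr[x_J=a]\le(\kappa/m)^{|J|}$ for all $J\subseteq[n]\setminus I$ and all $a$. A set is spread if its uniform distribution is.

\subsection{Spread sets}

\begin{lemma}\label{lem:part}
Let $X\subseteq[m]^n$, $I\subseteq[n]$ and $1\le\kappa<m$. There is a partition of $X$ into sets $X_t$, with associated sets $J_t\subseteq[n]\setminus I$, such that $X_t$ is constant on $J_t$ and $\kappa$-spread outside $I\cup J_t$. Each part is determined by $J_t$ and the values on it, and $\sum_t(\kappa/m)^{|J_t|}\le n^2$.
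\end{lemma}
\begin{proof}
Let $Z_t$ be the part of $X$ not yet used. Choose a maximal $J_t$, possibly empty, such that some pattern on $J_t$ has probability at least $(\kappa/m)^{|J_t|}$ in $Z_t$. Let $X_t$ be the elements of $Z_t$ with this pattern. Maximality gives spreadness. Finally $\sum_t|X_t|/|Z_t|\le1+\ln|X|\le n^2$.
\end{proof}

For $\alpha\in\Sigma^n$, let $\chi_\alpha(z)=(-1)^{\langle\alpha,z\rangle}$ and let $|\alpha|$ be the number of nonzero symbols of $\alpha$. Fix $Y$ and $I$. For uniform $y\in Y$, the coordinates of $y_x$ outside $I$ have density
\[
h_x=\sum_{\alpha:\ \alpha_I=0}\widehat Y(\alpha,x)\chi_\alpha,\qquad\text{where}\quad \widehat Y(\alpha,x)=\E_{y\in Y}\,\chi_\alpha(y_x).
\]
Let $\Delta_j(x)$ be the sum of $|\widehat Y(\alpha,x)|$ over these $\alpha$ with $|\alpha|=j$, and let $\Delta=\sum_{j\ge1}\Delta_j$. Then $|h_x-1|\le\Delta(x)$. If $X\times Y$ is aligned with $\rho$ and $I=\dom\rho$, then $\mu(Y)q^{|\rho|}\le1$ and
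\begin{equation}\label{eq:fibre}
\mu_z(X\times Y)=\mu(Y)q^{|\rho|}\cdot1_\rho(z)\cdot m^{-n}\sum_{x\in X}h_x(z).
\end{equation}

\begin{lemma}\label{lem:bias}
If $\mu(Y)\ge2^{-2n^3}$ and $x$ is $m^{9/10}$-spread outside $I$, then $(\E_x\Delta_j(x)^2)^{1/2}\le n^{-10j}$ for every $j\ge1$.
\end{lemma}
\begin{proof}
Fix $\alpha$ with support $J$ of size $j$. For $a\in[m]^J$ let $\gamma_a=\widehat Y(\alpha,a)$, and put $g(y)=\sum_a\gamma_a\chi_\alpha(y_a)$. For uniform $y$, this is a degree-$j$ polynomial in independent signs, with $\|g\|_2=\|\gamma\|_2$. Let $t=2n^3$. H\"older's inequality and hypercontractivity~\cite[Theorem~9.21]{OD} give
\[
\|\gamma\|_2^2=\E_{y\in Y}\,g(y)\le\mu(Y)^{-1/t}\|g\|_t\le2t^{j/2}\|\gamma\|_2 .
\]
Hence $\E_x\widehat Y(\alpha,x)^2\le4t^jm^{-j/10}$. Apply the triangle inequality over the at most $n^{2j}$ choices of $\alpha$.
\end{proof}

\begin{lemma}\label{lem:hard}
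Let $X\times Y$ be aligned with $\rho$ and $c$-easy, where $c\le n$. Suppose $\mu(Y)\ge2^{-n^3}$ and $X$ supports a distribution that is $m^{4/5}$-spread outside $\dom\rho$. Then $S{\restriction}\rho$ has a decision tree of depth $c$.
\end{lemma}
\begin{proof}
We walk down the protocol, keeping an aligned subrectangle on which the conditioned distribution of $x$ is $m^{9/10}$-spread outside the fixed coordinates. When Bob speaks, take the larger half of his set.

When Alice speaks, first discard the $x$ with $\Delta(x)>1/2$. By Lemma~\ref{lem:bias} this loses at most half of the probability. Take her more likely bit. Then condition on a maximal pattern, on a set $J$ of new coordinates, that has probability at least $m^{-|J|/10}$. Query $z_J$ and restrict Bob's set to agree with the answers. Since $\Delta(x)\le1/2$, a fraction at least $q^{-|J|}/2$ of his set remains.

After $k$ queries, Alice's set has probability at least $4^{-c}m^{-k/10}$ and at most $m^{-k/5}$. So $k\le c$, and Bob's set keeps measure at least $2^{-2n^3}$. At the leaf some $x$ has $\Delta(x)\le1/2$. Thus every $z$ consistent with the answers occurs as $y_x$, and the output of the leaf is correct for it.
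\end{proof}

\begin{lemma}\label{lem:junta}
For every rectangle $R$ and $1\le k\le n$ we can write
\[
\mu_z(R)=\sum_t\gamma_t1_{\rho_t}(z)h_t(z)+e(z),
\]
where $\gamma_t\ge0$, $\sum_t\gamma_t\le q^k$, $|\rho_t|\le k$ and $0\le e(z)\le n^{-10k}$. Each $h_t$ has constant term $1$, and its Fourier coefficients at level $j\ge1$ have total absolute value at most $n^{-10j}$.
\end{lemma}
\begin{proof}
Partition the rows by Lemma~\ref{lem:part} with $\kappa=n^{10}$. The parts with $|J_t|>k$ have total measure at most $n^{2-10(k+1)}$; put them in $e$. Split each other part according to Bob's symbols at the fixed pointers. The resulting rectangles with column measure below $2^{-n^3}$ contribute at most $q^{n+k}2^{-n^3}$; put them in $e$ too. Apply \eqref{eq:fibre} and Lemma~\ref{lem:bias} to the rest.
\end{proof}

\subsection{Pseudo-distributions}

Let $400\omega\le d\le n$. A \emph{pseudo-distribution of degree $d$} is a linear functional $\pE$ on functions $\Sigma^n\to\mathbb R$ such that $\pE[1]=1$, $\pE[1_\rho]\ge0$ for $|\rho|\le d$, and $\pE[\chi_\alpha]=0$ for $|\alpha|>d$. A true distribution is an example of degree $n$. We call $\pE$ \emph{fooling} if $\pE[1_\sigma]\le2^{-d}$ for every certificate $\sigma$.

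Define $\tau=n^{-d}$ and a signed measure on inputs by
\[
\nu(A)=\pE_z[\mu_z(A)].
\]
Since $|\pE[\chi_\alpha]|\le1$, the density of $\pE$, and hence that of $\nu$, has absolute value at most $\min\{q^n,2n^{2d}\}$.

We always have $|\pE[1_\rho\chi_\alpha]|\le1$, because $1_\rho\chi_\alpha$ has Fourier $\ell_1$-norm $1$. If $|\rho|,|\alpha|\le d/2$, then $|\pE[1_\rho\chi_\alpha]|\le\pE[1_\rho]$. So for $|\rho|\le d/2$ and $h$ with constant term $1$,
\begin{equation}\label{eq:pe}
\pE[1_\rho h]=\pE[1_\rho]\Big(1\pm\sum_{\alpha\ne0}|\hat h(\alpha)|\Big)\pm\sum_{|\alpha|>d/2}|\hat h(\alpha)|.
\end{equation}

\begin{lemma}\label{lem:nu}
Every rectangle has $\nu(R)\ge-\tau$, and $\nu(R')\le\nu(R)+2\tau$ for rectangles $R'\subseteq R$. If $\pE$ is fooling, every $\ell$-easy rectangle has $\nu(R)\le2^{\ell+1-d}$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:junta} with $k=\lfloor d/2\rfloor$. By \eqref{eq:pe}, $\nu(R)\ge-2q^kn^{-10(k+1)}-2n^{2d-10k}\ge-\tau$. The second claim follows because $R\setminus R'$ is a disjoint union of two rectangles.

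For the third, consider a leaf of the $\ell$-bit protocol with output $\sigma$, and split it by Alice's pointers on $\dom\sigma$. Each part lies in the rectangle that fixes just those pointers and the symbols $\sigma$, which has $\nu$-measure $m^{-|\sigma|}\pE[1_\sigma]$. So the leaf has measure at most $2^{-d}+2m^\omega\tau\le2^{1-d}$.
\end{proof}

\begin{lemma}\label{lem:dual}
If $S$ has no fooling pseudo-distribution of degree $d$, then $\dt{PPADS}(S)=O(d\log n)$.
\end{lemma}
\begin{proof}
Let $V=\sum_\sigma1_\sigma$, summed over certificates. Every pseudo-distribution of degree $d$ has $\pE[V]>2^{-d}$. By Farkas's lemma, $2^dV=1+\sum_{|\rho|\le d}\lambda_\rho1_\rho$ with $\lambda_\rho\ge0$. Evaluating at a point shows that $\lambda_\rho\le n^{O(d)}$.

Let $B=n^{O(d)}$ be an integer bounding the total absolute value of the coefficients of all the $1_\rho$, written as multilinear polynomials in bits. Multiply the identity by $B+1$ and round each $(B+1)\lambda_\rho$ down. The rounding error $g$ is a polynomial with integer coefficients of total absolute value at most $B$. So $B+g$ is a nonnegative integer combination of conjunctions, and
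\[
(B+1)2^dV=1+\sum_\rho\lfloor(B+1)\lambda_\rho\rfloor1_\rho+(B+g).
\]
This is a unary Sherali--Adams refutation of degree $O(d\log n)$ and size $n^{O(d)}$. By \cite[Theorem~3]{GHJ}, $\dt{PPADS}(S)$ is, up to a constant factor, the least degree plus log-size of such a refutation.
\end{proof}

\subsection{Lifting for \cl{PPADS}}

\begin{theorem}\label{thm:lift}
If $S$ has a fooling pseudo-distribution of degree $d$, then $\cc{PPADS}(S\circ\Ind)=\Omega(d)$. Consequently every $S$ satisfies $\dt{PPADS}(S)=O((\cc{PPADS}(S\circ\Ind)+\omega)\log n)$.
\end{theorem}
\begin{proof}
Take a formulation of cost $c$. On every input, the number of solutions is one more than the number of nodes other than $1$ that have an outgoing but no incoming edge. The status of a node is determined with $4c$ bits. Hence
\[
\sum_{R\in\mathcal A}1_R=1+\sum_{R\in\mathcal B}1_R
\]
for at most $2^{5c}$ rectangles, where those in $\mathcal A$ are $c$-easy. Applying $\nu$ and Lemma~\ref{lem:nu} gives $1\le2^{5c}(2^{c+1-d}+\tau)$, so $c=\Omega(d)$. The second statement follows from Lemma~\ref{lem:dual}, or from the trivial bound $O(n\log n)$ if the required degree exceeds $n$.
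\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ppads}]
Assign any $N$ or fewer pigeons to uniformly random distinct holes. These local distributions are consistent and contain no collision, so \pb{Pigeon} has a fooling pseudo-distribution of degree $N$. Apply Theorem~\ref{thm:lift}.
\end{proof}

\section{Disambiguation}\label{sec:dis}

This section proves our main technical result.

\begin{theorem}[Disambiguation]\label{thm:dis}
Let $S$ be $D$-glueable, with $c\ge1$ and $c^3\log^2n\le D\le n/2$. Let $R_1,R_2,\dots$ be at most $2^c$ rectangles whose pairwise intersections are $c$-easy. There is a protocol of cost $O(D)$ in which each leaf $w$ is of one of three kinds:
\begin{enumerate}
\item[(a)] $w\subseteq R_j$ for some $j$;
\item[(b)] $w\cap R_j$ is $O(D\log n)$-easy for every $j$;
\item[(c)] $w$ aborts.
\end{enumerate}
For every pseudo-distribution of degree $d\ge2D$, the aborting leaves have total $\nu$-measure at most $2^{1-5c}+2^{O(D)}\tau$.
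\end{theorem}

\subsection{Normalisation}

Let a rectangle be aligned with a closed assignment $\rho$. Its \emph{$\kappa$-normalisation} is the following protocol.
\begin{enumerate}
\item Alice partitions her current set by Lemma~\ref{lem:part} with $I=\dom\rho$ and names her part. Let $J$ be its set of new constant coordinates. If $J=\emptyset$, stop at a \emph{live} leaf.
\item Bob reveals the symbols to which Alice points in $J$. The players run the trees of (G3) for all $i\in J$. To query a new coordinate, Alice sends her pointer and Bob sends the symbol. All revealed symbols are added to $\rho$.
\item If some tree reached a dead leaf, stop at a \emph{dead} leaf. Otherwise $\rho$ is closed by (G1); repeat.
\end{enumerate}
The protocol tree includes all $q$ answers of Bob to each query, even those that make his set empty.

A live leaf is aligned with a closed assignment and is $\kappa$-spread outside its domain. A dead leaf is $O(D\log n)$-easy. If a leaf $L$ adds $k(L)$ coordinates to $\rho$, it is reached with $O(1+k(L)\log n)$ bits. At most one leaf has $k(L)=0$, and that leaf is live.

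\begin{lemma}\label{lem:kraft}
If $\lambda\ge1$ and $n^5(q\lambda)^4\le\kappa<m$, then $\sum_{L:\,k(L)\ge1}(\lambda/m)^{k(L)}\le2n^{-3}$.
\end{lemma}
\begin{proof}
Give each added coordinate weight $\lambda/m$. Consider one iteration with $J\ne\emptyset$. Each coordinate of $J$ has $q$ outcomes. At most $3|J|$ further coordinates are queried, each with at most $mq$ outcomes. So the outcomes of such an iteration have total weight at most
\[
\sum_{t:\,J_t\neq\emptyset}(q\lambda/m)^{|J_t|}(q\lambda)^{3|J_t|}\le n^{-5}\sum_t(\kappa/m)^{|J_t|}\le n^{-3}.
\]
A leaf with $k(L)\ge1$ is determined by one or more such iterations. Sum the geometric series.
\end{proof}

\subsection{The protocol}

Set
\[
\kappa_1=n^{10},\qquad\theta=n^{16}/m,\qquad\kappa_2=n^{80},\qquad k_0=4c .
\]
The protocol has $T=O(c)$ rounds and fixes at most $p=O(c^3\log n)$ coordinates. The constants are chosen in Lemma~\ref{lem:abort}. Note that $p+2k_0\le D$.

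\paragraph{State.}
Each round starts at a node $v=X_v\times Y_v$. It is aligned with a closed assignment $\rho_v$ of size at most $p$, and $X_v$ is $\kappa_1$-spread outside $\dom\rho_v$.

Both players also know a list of \emph{pieces}. A piece $P=X_P\times Y_P$ is a subrectangle of $v\cap R_j$ for some $j$, and pieces with the same $j$ are disjoint. It is aligned with a closed assignment $\rho_P\supseteq\rho_v$. The set $X_P$ is nonempty and $\kappa_2$-spread outside $\dom\rho_P$. The set $\own(P)=\dom\rho_P\setminus\dom\rho_v$ has size at most $k_0$. Define
\[
r(P)=\frac{|X_P|}{|X_v|},\qquad W(P)=\sqrt{r(P)\,\theta^{|\own(P)|}},\qquad\Phi=\sum_PW(P).
\]
We call $W(P)$ the \emph{weight} of $P$, and use the same notation for any aligned subrectangle of $v$. Spreadness of $X_v$ gives $r(P)\le(\kappa_1/m)^{|\own(P)|}$, and therefore
\begin{equation}\label{eq:rW}
r(P)\le n^{-3|\own(P)|}\,W(P).
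\end{equation}

To \emph{refine} a rectangle, the players compute the leaves of its $\kappa_2$-normalisation. This takes no communication. Leaves with more than $k_0$ own coordinates are set aside as \emph{frozen}. Of the others, the dead leaves are discarded and the live leaves become pieces. Initially $v$ is the whole input space, and the pieces are obtained by refining every $R_j$.

\paragraph{Two ways to be apart.}
Distinct pieces $P,P'$ are \emph{column-apart} if $\mu(Y_P\cap Y_{P'})<2^{-n^3}$. They are \emph{row-apart} if $\own(P)\cap\own(P')\ne\emptyset$, or if there are numbers $g_\pi\ge0$, indexed by the nonempty pointer patterns $\pi$ on coordinates outside $\dom\rho_P\cup\dom\rho_{P'}$, such that
\begin{equation}\label{eq:cover}
\sum_\pi g_\pi m^{-|\pi|/5}\le1\qquad\text{and}\qquad\sum_{\pi\subseteq x}g_\pi\ge1\quad\text{for all }x\in X_P\cap X_{P'}.
\end{equation}

\begin{lemma}\label{lem:apart}
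Any two distinct pieces are column-apart or row-apart.
\end{lemma}
\begin{proof}
Suppose not. The own sets are disjoint, so $\rho=\rho_P\cup\rho_{P'}$ is consistent, closed, and of size at most $D$. Since \eqref{eq:cover} has no solution, linear programming duality gives a distribution on $X_P\cap X_{P'}$ that is $m^{4/5}$-spread outside $\dom\rho$. In particular $P\cap P'\ne\emptyset$. So the pieces come from different rectangles $R_j$, and $P\cap P'$ is $c$-easy. Lemma~\ref{lem:hard} now contradicts (G2).
\end{proof}

\paragraph{A round.}
If there are no pieces, the round does nothing. Otherwise call a piece \emph{column-heavy} if the pieces column-apart from it have total weight at least $\Phi/3$.

\medskip\noindent\emph{Step 1: announcement.} Use the first case that applies.
\begin{enumerate}
\item[A.] \emph{Some piece $P$ has weight at least $\Phi/4$.} Bob says whether $y\in Y_P$, and then Alice says whether $x\in X_P$. If both say yes, stop at a leaf of kind (a). Otherwise drop $P$.
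\item[B.] \emph{The column-heavy pieces have total weight at least $\Phi/2$.} If $y$ lies in the column set of one of them, Bob names it, and all pieces column-apart from it are dropped. Otherwise he says so, and all column-heavy pieces are dropped.
\item[C.] \emph{Otherwise}, call the pieces that are not column-heavy \emph{row-heavy}. They have total weight above $\Phi/2$. By Lemma~\ref{lem:apart}, each is row-apart from pieces of total weight above $\Phi/3$. Construct disjoint sets $A_1,A_2,\dots$ greedily: while some row-heavy piece $P_t$ has at least half of its rows outside the earlier sets, let $A_t$ consist of those rows. Alice names the set $A_t$ containing $x$, or says that there is none.
\end{enumerate}

\noindent\emph{Step 2: normalisation.} The players run the $\kappa_1$-normalisation of their current rectangle. If a message of Alice would bring the number of fixed coordinates above $p$, she aborts instead. A dead leaf is a leaf of kind (b). A live leaf $w$ starts the next round.

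\medskip\noindent\emph{Step 3: refinement.} Consider each piece $P$ that was not dropped, for which $X_P\cap X_w\neq\emptyset$ and $\rho_P$ is consistent with $\rho_w$. The rectangle $P\cap w$ is aligned with the closed assignment $\rho_P\cup\rho_w$. Refine it to obtain the new pieces.

\medskip
After $T$ rounds, Alice aborts if $x$ lies in the row set of a current piece or of a leaf frozen along the way. Otherwise the protocol stops at a leaf of kind (b).

\paragraph{Cost.}
By Lemma~\ref{lem:kraft} with $\lambda=1$, a refinement creates at most $2m^{k_0}$ pieces. So the number of possible announcements in a round is at most $A=2^{O(c^2\log n)}$. The total cost is $O(T\log A+p\log n)=O(D)$.

\paragraph{Correctness.}
Call $y$ \emph{bad} if it lies in $Y_P\cap Y_{P'}$ for a column-apart pair at some node. The bad columns have measure at most $2^{O(D)-n^3}$. We let Bob abort at the very start if $y$ is bad. As $\nu$ has density at most $q^n$, this changes the $\nu$-measure of the aborting inputs by at most $\tau$. We therefore ignore this initial step when bounding that measure.

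If $y$ is not bad, a piece containing $(x,y)$ is never dropped. Suppose the protocol completes $T$ rounds without aborting and $(x,y)\in R_j$. Follow the leaves containing $(x,y)$ through the successive refinements of $R_j$. None is frozen and none is a final piece, so the sequence ends at a discarded dead leaf. Given $j$, the players can find this leaf with $O(Tk_0\log n)$ bits by running the normalisations. They can then solve the problem with $O(D\log n)$ bits. So the final leaves are indeed of kind (b).

\subsection{The potential drops}

We first analyse a game in which an \emph{adversary} plays Bob's part. He chooses each message as a function of the transcript, with no need to be consistent with any $y$. Alice's input is uniform. At each node $v$ it is therefore uniform in $X_v$.

Let $\Phi'$ be the total weight of all leaves produced in Step 3, including frozen and dead ones. Put $\Phi'=0$ if the protocol has stopped.

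\begin{lemma}\label{lem:drop}
From any node and against any adversary, $\E[\Phi']\le(1-\frac1{200})\Phi$.
\end{lemma}
\begin{proof}
Fix the adversary. The nodes $w$ that reach Step 3 have disjoint row sets. Put
\[
a_w=|X_w|/|X_v|,\qquad r_w(P)=|X_P\cap X_w|/|X_v|.
\]
Then $\sum_wa_w\le1$ and $\sum_wr_w(P)\le r(P)$. We first show that a piece loses almost all its weight whenever its own set changes.

\emph{New own coordinates.} Consider the leaves $L$ of the refinement of $P\cap w$. If Bob answers uniformly at random, a row $x\in X_L$ reaches $L$ with probability $q^{-k(L)}$. Hence $\sum_L|X_L|q^{-k(L)}\le|X_P\cap X_w|$. Cauchy--Schwarz and Lemma~\ref{lem:kraft} with $\lambda=qn^{16}$ give
\begin{equation}\label{eq:new}
\sum_{L:\,k(L)\ge1}\sqrt{|X_L|\theta^{k(L)}}\le\sqrt{|X_P\cap X_w|}\,\Big(\sum_{L:\,k(L)\ge1}(q\theta)^{k(L)}\Big)^{1/2}\le\frac1n\sqrt{|X_P\cap X_w|}.
\end{equation}
Define
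\[
F_w(P)=\sqrt{a_w\,r_w(P)\,\theta^{|\own(P)\setminus\dom\rho_w|}}.
\]
The leaves with $k(L)\ge1$ contribute at most $F_w(P)/n$ to $\E[\Phi']$. The leaf with $k(L)=0$, if it exists, contributes at most $F_w(P)$.

\emph{Own coordinates that become public.} Fix a nonempty $K\subseteq\own(P)$. Consider the nodes $w$ with $\own(P)\cap\dom\rho_w=K$ and $r_w(P)>0$. All their rows have $P$'s pointers on $K$, so their $a_w$ sum to at most $(\kappa_1/m)^{|K|}$. By Cauchy--Schwarz, their $F_w(P)$ sum to at most $n^{-3|K|}W(P)$. Summing over $K\ne\emptyset$ gives at most $2W(P)/n^2$. The nodes with $K=\emptyset$ have $\sum_wF_w(P)\le W(P)$.

Say that $P$ \emph{survives} at $w$ if $\own(P)\cap\dom\rho_w=\emptyset$ and the refinement of $P\cap w$ has a leaf with $k(L)=0$. We have shown that
\begin{equation}\label{eq:main}
\E[\Phi']\le\frac{2\Phi}n+\sum_{P\text{ not dropped}}\theta^{|\own(P)|/2}\sum_{w:\,P\text{ survives at }w}\sqrt{a_wr_w(P)}.
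\end{equation}
The term of $P$ is at most $W(P)$. It suffices to show that the sum over $P$ is at most $(1-\frac1{120})\Phi$. In cases A and B this is immediate, since weight at least $\Phi/4$ is dropped. In case C let $U=\bigcup_tA_t$ and $u=|U|/|X_v|$.

\emph{Case C with $u\le1/10$.} By the stopping rule, a row-heavy piece $P$ has a fraction $s\ge1/2$ of its rows in $U$. Apply Cauchy--Schwarz separately inside and outside $U$. The term of $P$ is at most
\[
W(P)\big(\sqrt{su}+\sqrt{(1-s)(1-u)}\big)\le0.9\,W(P).
\]
The row-heavy pieces have weight above $\Phi/2$, so we save at least $\Phi/20$.

\emph{Case C with $u>1/10$.} We claim that if $P$ is row-apart from $P_t$, then the nodes at which $P$ survives cover at most half of $A_t$.

Every node $w$ with $X_w\subseteq A_t$ has $\own(P_t)\subseteq\dom\rho_w$, because $X_w$ is constant on $\own(P_t)$ and spread outside $\dom\rho_w$. So if the two own sets meet, $P$ survives at no such node.

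Otherwise take $g$ as in \eqref{eq:cover} for the pair $P,P_t$. Suppose $P$ survives at $w$. Then $X_P\cap X_w\subseteq X_P\cap X_{P_t}$ has a nonempty subset that is $\kappa_2$-spread outside $\dom\rho_P\cup\dom\rho_w$. Averaging the covering inequality over this subset gives $G(w)\ge1$, where
\[
G(w)=\sum_{\pi\text{ consistent with the fixed pointers of }w}g_\pi\,(\kappa_2/m)^{|\dom\pi\setminus\dom\rho_w|}.
\]
Now average $G(w)$ over $A_t$. Since $A_t$ is at least half of $X_{P_t}$, each subpattern $\pi'\subseteq\pi$ has probability at most $2(\kappa_2/m)^{|\pi'|}$ in $A_t$. Summing over the possible parts $\pi'$ of $\pi$ that lie in $\dom\rho_w$, we get
\[
\sum_{w:\,X_w\subseteq A_t}\frac{|X_w|}{|A_t|}G(w)\le2\sum_\pi g_\pi(2\kappa_2/m)^{|\pi|}\le4\kappa_2m^{-4/5}\le\frac12 .
\]
This proves the claim.

Let $b(P)$ be the sum of $|A_t|/|X_v|$ over the $t$ for which $P_t$ is row-apart from $P$. By the claim and Cauchy--Schwarz, the term of $P$ in \eqref{eq:main} is at most $W(P)\sqrt{1-b(P)/2}\le W(P)(1-b(P)/4)$. Each $P_t$ is row-heavy, so $\sum_PW(P)b(P)\ge u\Phi/3\ge\Phi/30$. We save at least $\Phi/120$.
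\end{proof}

\begin{lemma}\label{lem:abort}
For suitable $T=O(c)$ and $p=O(c^3\log n)$, every adversary makes the protocol abort with probability at most $2^{-10c}$.
\end{lemma}
\begin{proof}
By the calculation in \eqref{eq:new}, the leaves of the initial refinements have total weight at most $2^{c+1}$. By Lemma~\ref{lem:drop}, the leaves produced in round $t$ have expected total weight at most $2^{c+1}(1-\frac1{200})^t$. Using \eqref{eq:rW}, the probability that $x$ lies in the rows of a final piece or a frozen leaf is at most
\[
2^{c+1}(1-\tfrac1{200})^T+200\cdot2^{c+1}n^{-3k_0}.
\]
This is at most $2^{-10c-1}$ for a suitable $T=O(c)$.

It remains to consider aborts in Step 2. Sum $(2/m)^{|\rho_w|}$ over the nodes $w$ at which round $t$ would end if its normalisation were not cut off. By Lemma~\ref{lem:kraft} with $\lambda=2$, this sum is at most $(2A)^t$. Each such node is reached with probability at most $m^{-|\rho_w|}$. So some round exceeds $p$ coordinates with probability at most $T(2A)^T2^{-p}$. This is at most $2^{-10c-1}$ for a suitable $p=O(c^3\log n)$.
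\end{proof}

\subsection{From adversaries to pseudo-distributions}

We finish the proof of Theorem~\ref{thm:dis}. Regard Alice's last message as one more round. For a node $v$, let $\beta(v)$ be the largest probability of aborting that an adversary can achieve from $v$. Thus $\beta=1$ at aborting leaves and $\beta=0$ at other leaves.

Each round opens with at most one unrestricted message of Bob. After that he only reveals symbols at fixed pointers. Let $v$ start a round, and let $v'=X_v\times Y_{v'}$ be a node just after Bob's opening message. Let $w$ range over the nodes below $v'$ at which the round ends. We claim that
\begin{equation}\label{eq:transfer}
\sum_w\nu(w)\sqrt{\beta(w)}\le(1+n^{-9})\,\nu(v')\sqrt{\beta(v)}+2^{O(D)}\tau .
\end{equation}

If $\mu(Y_{v'})<2^{-n^3}$, this follows from the density bound on $\nu$. Otherwise define $h_x$ and $\Delta$ from $Y_{v'}$ and $I=\dom\rho_v$, and put $\gamma=\mu(X_v)\mu(Y_{v'})q^{|\rho_v|}\le1$. The set $Y_w$ is obtained from $Y_{v'}$ by fixing the symbols of $\rho_w$, so \eqref{eq:fibre} gives
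\[
\mu_z(w)=\gamma\,1_{\rho_w}(z)\,\E_{x\in X_v}[1_{X_w}(x)h_x(z)].
\]
Since $|\rho_w|\le d/2$, we may apply \eqref{eq:pe} and Lemma~\ref{lem:bias} to get
\begin{equation}\label{eq:nuw}
\nu(w)=\gamma\,\pE[1_{\rho_w}]\cdot\E_{x\in X_v}[1_{X_w}(x)(1\pm\Delta(x))]\pm\tau .
\end{equation}
The same formula for $v'$ itself gives $\nu(v')=\gamma\,\pE[1_{\rho_v}](1\pm2n^{-10})\pm\tau$.

If $\pE[1_{\rho_v}]=0$, then every $\pE[1_{\rho_w}]$ vanishes and we are done. Otherwise consider the randomised adversary who moves to $v'$ and then draws each symbol according to $\pE$, conditioned on the symbols revealed so far. Against him, a row $x\in X_w$ reaches $w$ with probability $\pE[1_{\rho_w}]/\pE[1_{\rho_v}]$. In this experiment $\E[\beta(w)]\le\beta(v)$, and
\[
\E\big[(1+\Delta(x))\sqrt{\beta(w)}\big]\le(1+2n^{-10})\sqrt{\beta(v)}
\]
by Cauchy--Schwarz and Lemma~\ref{lem:bias}. Together with \eqref{eq:nuw}, this proves \eqref{eq:transfer}.

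Sum \eqref{eq:transfer} over $v'$ and iterate over the rounds. There are $2^{O(D)}$ nodes, each of measure at least $-\tau$. So the aborting leaves have total measure at most
\[
(1+n^{-9})^{T+1}\sqrt{\beta(\text{root})}+2^{O(D)}\tau\le2^{1-5c}+2^{O(D)}\tau
\]
by Lemma~\ref{lem:abort}. This proves Theorem~\ref{thm:dis}.\qed

\section{Proofs of Separations}

\subsection{Lower bound for \cl{PPP}}

\begin{theorem}\label{thm:general}
Suppose $S$ is $D$-glueable and has a fooling pseudo-distribution of degree $d\ge D\log^2n$. Then $\cc{PPP}(S\circ\Ind)\ge\frac12(D/\log^2n)^{1/3}$.
\end{theorem}
\begin{proof}
Suppose there is a \cl{PPP}-protocol of smaller cost $c$, with $M\le2^c$ holes. Fix a hole. Let $R_1,R_2,\dots$ be the leaves of the pigeons' protocols that select it. There are at most $2^{2c}$ of them, and their pairwise intersections are empty or $c$-easy.

Apply Theorem~\ref{thm:dis} with parameter $2c$, and split each $R_j$ along the leaves $w$ of the resulting protocol. By Lemma~\ref{lem:nu}, up to an additive error of $2^{O(D\log n)-d}$,
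\[
\sum_j\nu(R_j\cap w)\le\begin{cases}\nu(w)&\text{if $w$ is of kind (a) or (b),}\\2^{2c}\nu(w)&\text{if $w$ aborts.}\end{cases}
\]
Summing over $w$ gives
\[
\sum_j\nu(R_j)\le1+2^{2c}\cdot2^{1-10c}+2^{O(D\log n)-d}\le1+2^{-2c}.
\]
The leaves of each pigeon's protocol partition the inputs, so their measures sum to $1$. Summing over the holes yields $M+1\le M(1+2^{-2c})$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fool}
\pb{SoD} and \pb{Halving} have fooling pseudo-distributions of degree $N^{\Omega(1)}$.
\end{lemma}
\begin{proof}
G\"o\"os et al.\ prove $\dt{PPADS}(\pb{SoD})\ge N^{\Omega(1)}$~\cite[Lemma~3 and Theorem~3]{GHJ}. So the first claim follows from Lemma~\ref{lem:dual}.

For \pb{Halving} let $d=\lfloor\sqrt N\rfloor$. As in Grigoriev's knapsack bound~\cite{Gri}, we pretend that the number of active tokens is fractional. Put
\[
s_i=N/2+2^{-i}\ \ (0\le i<N),\qquad s_N=N/2,\qquad t_i=s_i+N/2 .
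\]
Let $\rho$ be a closed assignment of size at most $4d$. Suppose it makes $a_i$ tokens of level $i$ active and $b_i$ inactive, and matches $k_i$ pairs at interface $i$. With $(s)_k$ denoting the falling factorial, give $\rho$ the value
\[
\prod_{0<i<N}\frac{(s_i)_{a_i}(N-s_i)_{b_i}}{(N)_{a_i+b_i}}\ \prod_{0\le i<N}\frac1{(t_i)_{k_i}}>0.
\]
Here we require the assigned pointers of inactive elements to take a fixed default value, and give value $0$ otherwise.

Extend $\rho$ by one of the trees from Lemma~\ref{lem:glue}, and sum the values of the closed outcomes. A new activity bit multiplies the value by
\[
\frac{(s_i-a_i)+(N-s_i-b_i)}{N-a_i-b_i}=1.
\]
For the pointer of an unmatched active element at interface $i$, sum over the possible partners. Those on the left give the factor $(s_i+N/2-k_i)/(t_i-k_i)=1$. Those on the right give $(2s_{i+1}-k_i)/(t_i-k_i)$. This equals $1$ for $i<N-1$, and is $1\pm2^{1-N}$ for $i=N-1$.

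For a set of at most $d$ variables, run all their trees and normalise the values of the closed outcomes. This gives a local distribution on the set that contains no certificate. By the calculation above, these distributions are consistent under restriction up to $\ell_1$-error $\varepsilon=O(d2^{-N})$.

For $|\alpha|\le d$, let $\pE_0[\chi_\alpha]$ be the expectation under the local distribution on the support of $\alpha$. Since $1_\rho$ has Fourier $\ell_1$-norm $1$, the number $\pE_0[1_\rho]$ is within $\varepsilon$ of the local probability of $\rho$. Mix $\pE_0$ with the uniform distribution, giving the latter weight $\varepsilon q^d$. The result is a pseudo-distribution in which each certificate has mass at most $\varepsilon+\varepsilon q^d\le2^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ppp}]
Take $S_1=\pb{SoD}\circ\Ind$ and $S_2=\pb{Halving}\circ\Ind$. Their inputs have length $N^{\Theta(1)}$. Combine Lemmas~\ref{lem:glue} and~\ref{lem:fool} with Theorem~\ref{thm:general}, using $D=N^\delta$ for a small constant $\delta>0$.
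\end{proof}

\subsection{Lower bound for \cl{UEOPL}}

\begin{proof}[Proof of Theorem~\ref{thm:ueopl}]
Let $D=\lfloor N^{1/3}\rfloor$. Suppose $\pb{Line}\circ\Ind$ has a \cl{UEOPL}-formulation of cost $c$ with $(3c)^3\log^2n\le D$.

\emph{An ordinary protocol.} The activity of a node in the formulation is determined with $2c$ bits. For each row, take the leaves at which some node of that row is active. There are at most $2^{3c}$, and their pairwise intersections are empty or $c$-easy. So Theorem~\ref{thm:dis} gives a protocol for each row. A leaf of kind (a) identifies an active node.

If node $(1,1)$ is inactive, we have a solution. Otherwise use binary search with the row protocols, as in the black-box argument of~\cite{GHJ}. Unless one of them aborts, we find an active node that is either in the last row or is followed by a row whose protocol ends at a leaf $w$ of kind (b). The first case gives a solution, and so does an inactive successor. If the successor is active, we have found a rectangle $R_j$ containing the input, and $w\cap R_j$ is easy.

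This gives a protocol $\Pi$ of cost at most $k=D^2$ that never errs. Apply Theorem~\ref{thm:dis} to the point mass at $z$, and take a union bound over the rows. For every $z$, the protocol $\Pi$ aborts with $\mu_z$-probability at most $1/100$.

\emph{No such protocol exists.} By Lemma~\ref{lem:junta}, the $\mu_z$-probability that $\Pi$ reports an active node $u$ in the last row of \pb{Line} is $(1\pm o(1))J_u(z)+e_u(z)$. Here $J_u$ is a nonnegative combination of terms $1_\rho$ with $|\rho|\le k$, the $e_u$ are nonnegative, and $\sum_ue_u=o(1)$.

Let $z^1$ consist of a uniformly random line from $u^*$ to a node $u_1$ in the last row. All other nodes are inactive, with default pointers. Since $u_1$ is the only solution, $\E J_{u_1}(z^1)\ge0.98$. Obtain $z^2$ by adding a uniformly random disjoint line from the first row to a node $u_2$ in the last row. A term true on $z^1$ stays true with probability at least $1-k/(N-1)$. So $\E J_{u_1}(z^2)\ge0.97$.

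We finish with the rerouting argument of~\cite[Claim~1]{GHJ}. Each term misses two consecutive rows below $u^*$. Crossing the two lines between these rows preserves the distribution of $z^2$ and the value of the term, and exchanges $u_1$ with $u_2$. Hence $\E J_{u_2}(z^2)\ge0.97$ as well. Two different outputs of $\Pi$ then have total probability above $1$, a contradiction. So $\cc{UEOPL}(\pb{Line}\circ\Ind)\ge N^{\Omega(1)}$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:clique}]
List the $\ell=N^{O(1)}$ rectangles $X_i\times Y_i$ obtained by fixing a certificate of \pb{SoD} and Alice's pointers on its domain. Let $a(x)_i=1$ iff $x\in X_i$, and $b(y)_i=0$ iff $y\in Y_i$. Up to $O(\log N)$ bits of communication, solving $\pb{SoD}\circ\Ind$ is the same as finding $i$ with $a(x)_i=1$ and $b(y)_i=0$. This problem has \cc{PLS}-cost $O(\log N)$. By Razborov's characterisation~\cite{Raz,GKRS}, a polynomial-size monotone circuit $f$ therefore has $f(a(x))=1$ and $f(b(y))=0$ for all $x,y$.

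Take a clique--colouring program for $f$ of size $s$. Alice has a $k$-clique for $a(x)$, and Bob has a $(k-1)$-colouring for $b(y)$. For pigeon $j$, Alice sends the $j$-th vertex of her clique and Bob sends its colour. Two colliding pigeons give an edge present under $a(x)$ and absent under $b(y)$, whose label is a solution. This is a \cl{PPP}-protocol of cost $O(\log s+\log\ell)$. Theorem~\ref{thm:ppp} gives $\log s\ge\ell^{\Omega(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zns}]
Consider the CNF encoding of \pb{Halving}. Let $B_i(z)$ be the number of active tokens on level $i$, minus $N/2$. At interface $i$, the number of active left elements minus the number of active right elements is $B_i-2B_{i+1}$. The properly matched elements cancel in this difference. Each remaining element is counted by multiples of certificate indicators, with integer coefficients, degree $O(\log n)$ and polynomial size. Therefore
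\[
\sum_{i=0}^{N-1}2^i(B_i-2B_{i+1})=B_0-2^NB_N=1
\]
is a $\mathbb Z$-Nullstellensatz refutation of the stated degree and size. Reducing it modulo a prime $p$ places \pb{Halving} in $\cl{PPA}_p^{dt}$~\cite{GKRS,Kam}.

Theorem~\ref{thm:ppp} implies $\dt{PPP}(\pb{Halving})\ge n^{\Omega(1)}$. The same bound then holds for \dt{PPADS} and \dt{PPAD}. These two measures characterise unary Sherali--Adams and unary Nullstellensatz~\cite[Theorem~3]{GHJ}.
\end{proof}

\end{document}
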